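\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\e{\varepsilon}\def\id{\mathrm{id}}\def\one{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{claim}[proposition]{Claim}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\newtheorem{defalph}[theoalph]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}
\title{Capture into resonance for weakly dissipative non-integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A weak dissipation turns the elliptic islands of an area-preserving system into competing attractors. When the system is integrable, the probability of ending in each of them is given by a classical formula of Arnold. We prove that this formula survives the loss of integrability. It holds for small conservative perturbations however weak the dissipation is compared with them, hence in the presence of homoclinic tangles and of arbitrarily many secondary attractors. Far from integrability, we show that a generic elliptic point becomes a sink whose basin keeps a definite area as the dissipation vanishes. Finally, we prove the Goldreich--Peale capture formula for the non-averaged spin-orbit equation.
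\end{abstract}

\section{Introduction}

This paper is about the following question: given an area-preserving map with a very small dissipation added, how large are the basins of its attractors? The best known instance is the spin of Mercury, which tidal friction has brought into the $3{:}2$ resonance. The basins are so finely interwoven that only their local densities can be expected to converge. These densities are called \emph{probabilities of capture}.

For an integrable system the answer is a ratio of fluxes through the separatrices. It goes back to Lifshitz--Slutskin--Nabutovskii \cite{LSN}, Arnold \cite{Arnold} and Goldreich--Peale \cite{GP}, and it was proved by Neishtadt, see \cite{Nei} and the references there, as well as \cite{BF}. To our knowledge, the most general result is that of Neishtadt--Okunev \cite{NO}. It allows a time-periodic perturbation, whose size $\mu$ is at most of the order of the dissipation $\e$.

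The picture is different when $\e\ll\mu$, and in particular when $\e\to0$ for a fixed non-integrable system. Separatrices are replaced by homoclinic tangles, where orbits may linger for arbitrarily long times. Every elliptic periodic orbit eventually becomes a sink, so that the number of attractors is typically unbounded \cite{FGHY}. As far as we know, the probabilities of capture in this regime have only been obtained heuristically or numerically. Chirikov--Izraelev \cite{CI} and Lieberman--Tsang \cite{LT} related them to the areas of the islands; see \cite[Section 8]{Itin} for a recent statement of this expectation. Sim\'o--Vieiro \cite{SV} computed their conservative limit from an interpolating flow, that is, in the absence of homoclinic points. For the spin-orbit equation, basins were estimated locally by Biasco--Chierchia \cite{BC} and measured numerically by Celletti--Chierchia \cite{CC}. Our purpose is to remove every restriction on the ratio $\e/\mu$.

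Let $M$ be the plane or a cylinder, with its area $m$. Diffeomorphisms are of class $C^\infty$ and isotopic to the identity. An area-preserving map is \emph{exact} if it preserves the integral of $y\,dx$ over every loop; for contractible loops this is automatic.

\begin{defalph}\label{def pert}
Let $f$ be an area-preserving diffeomorphism of $M$. A \emph{weak perturbation} of $f$ with \emph{drift} $Z$ is a sequence of diffeomorphisms
\[
g_n=f_n\circ h_n,\qquad h_n=\id+\e_nZ_n,
\]
where the $f_n$ are exact area-preserving, $f_n\to f$ in $C^\infty_{\rm loc}$, $Z_n\to Z$ in $C^2_{\rm loc}$, and $0<\e_n\to0$.
\end{defalph}

No relation is assumed between $\e_n$ and the distance from $f_n$ to $f$.

\begin{remark}\label{rem flows}
Consider an equation $\dot z=X_{H+\mu H_1(\cdot,t)}(z)+\e Y_t(z)$, which is smooth, complete and $1$-periodic in $t$. Along any sequence $(\mu_n,\e_n)\to(0,0^+)$, its time-one maps form a weak perturbation of the time-one map $\phi_H^1$ of $H$, with drift $Z=\int_0^1(\phi_H^t)^*Y_t\,dt$. The fields $Z$ and $\int_0^1Y_t\,dt$ have the same flux through every closed orbit of $H$.
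\end{remark}

We call $f$ \emph{integrable} if $f=\phi_H^1$ for a proper Morse function $H$ with finitely many critical points, and if the derivative of the period with respect to the energy is non-zero on almost every closed orbit. The last condition is automatic when $H$ is analytic and has a saddle. The connected components of the level sets of $H$ form a tree. Its vertices are the \emph{centers} and the \emph{separatrices}, and its \emph{edges} are open annuli foliated by closed orbits. By Stokes' theorem, the flux of $Z$ through a closed orbit has a limit when the orbit tends to a separatrix $\Sigma$ along an edge $e$. We denote this limit by $\Phi_e(\Sigma)$, counted positively away from $\Sigma$. Note that $\sum_e\Phi_e(\Sigma)=0$.

\begin{defalph}\label{def drift}
Let $\Gamma$ be a closed orbit of $H$, and let $D$ be a component of $M\setminus\Gamma$. A point $z\notin\overline D$ of an edge \emph{drifts into} $D$ if the path from $z$ to $\Gamma$ in the tree has the following properties:
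\begin{enumerate}
\item the flux of $Z$ through each closed orbit of the path, endpoints included, is positive in the direction of the path;
\item at each separatrix $\Sigma$ of the path, $\Phi_e(\Sigma)>0$ for all adjacent edges $e$ except the edge of arrival.
\end{enumerate}
Denoting by $\mathrm{in}$ and $\mathrm{out}$ the edges along which the path reaches and leaves $\Sigma$, we then set
\[
P_D(z):=\prod_\Sigma\frac{\Phi_{\rm out}(\Sigma)}{|\Phi_{\rm in}(\Sigma)|}\,.
\]
\end{defalph}

This product is Arnold's probability. The main result of Section \ref{sec capture} is that it governs all weak perturbations.

\begin{theoalph}\label{thm capture}
Let $(g_n)$ be a weak perturbation of an integrable map, and let $C_n$ be the set of points whose $g_n$-orbit eventually remains in $D$ forever. For every bounded Borel set $A$ of points which drift into $D$,
\[
\lim_{n\to\infty}m(A\cap C_n)=\int_AP_D\,dm\,.
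\]
\end{theoalph}

A captured orbit still has to pass the island chains which lie between the separatrix and the center. For a typical non-integrable map such chains accumulate on the center, so the basin of the central sink contains no disc of fixed radius. In Section \ref{sec elliptic} we show that this basin is nevertheless large. Here $f$ need not be close to an integrable map. We call an elliptic periodic point \emph{generic} if its multipliers are not roots of unity of order at most $4$ and its first Birkhoff coefficient is non-zero.

\begin{theoalph}\label{thm elliptic}
Let $p$ be a generic elliptic point of period $q$ of an area-preserving diffeomorphism $f$. Let $(g_n)$ be a weak perturbation of $f$ such that $\sum_{i=0}^{q-1}\dv Z(f^i(p))<0$. There are $C,r_0,n_0$ such that, for $n\ge n_0$, the map $g_n^q$ has a sink $p_n$, with $p_n\to p$, whose basin $B_n(p)$ satisfies
\[
m\big(\{z:|z-p_n|\le r\}\setminus B_n(p)\big)\le Cr^{2+1/3},\qquad\forall\,r\le r_0\,.
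\]
\end{theoalph}

The proof is local. Hence it also applies to dissipative standard maps, and to the dissipative billiards of \cite{BFL}, at any generic elliptic orbit. The two theorems together determine the basins themselves.

\begin{coralph}\label{cor basins}
Let $(g_n)$ be a weak perturbation of an integrable map.
\begin{enumerate}
\item If $p$ is a generic center with $\dv Z(p)<0$ and $D$ is a small invariant disc around $p$, then Theorem \ref{thm capture} holds with $B_n(p)$ in place of $C_n$.
\item Assume that $M=\R^2$, that $\dv Z<0$, and that all centers are generic. Then $m\big(A\setminus\bigcup_pB_n(p)\big)\to0$ for every bounded Borel set $A$, where $p$ ranges over the centers.
\end{enumerate}
\end{coralph}

In the second case, all the other attractors together attract a vanishing proportion of the initial conditions, however many they are.

Section \ref{sec spin} deals with the spin-orbit equation with linear tidal torque,
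\begin{equation}\label{eq spin}
\ddot x+\eta(\dot x-\nu)+\mu\sum_{j\in\Z}c_j\sin(x-jt)=0,\qquad x\in\R/2\pi\Z\,.
\end{equation}
Here $x$ is twice the rotation angle of the body, $\mu$ measures its equatorial asymmetry, and $\eta$ the friction. The number $\nu$ and the rapidly decreasing real sequence $(c_j)$ are determined by the eccentricity of the orbit. The $k{:}2$ resonance is a periodic solution with $x(t+2\pi)=x(t)+2\pi k$. Goldreich and Peale derived its probability of capture after discarding all the terms with $j\neq k$. This probability tends to zero with $\mu$, so a finer statement than Theorem \ref{thm capture} is needed.

\begin{theoalph}\label{thm spin}
Let $k>\nu$ be an integer with $c_k\neq0$, and let $k<a<b<k+1$. For $\mu>0$ and $\eta/\mu>0$ small, equation \eqref{eq spin} has an attracting $k{:}2$ resonance. As $\mu\to0$ and $\eta/\mu\to0$, the proportion of the initial conditions in $\{a<\dot x(0)<b\}$ which converge to it is
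\[
(1+o(1))\,\frac{8\sqrt{\mu|c_k|}}{\pi(k-\nu)}\,.
\]
\end{theoalph}

There is no lower bound on $\eta$. For $k=3$, $c_3\approx0.65$, $\nu\approx2.51$ and $\mu=3\cdot10^{-4}$, the leading term is the classical $7\%$ for Mercury.

Our starting point is an argument that Bernardi--Florio--Leguil \cite[Section 6.3]{BFL}, following Le Calvez \cite{LC}, use for Birkhoff attractors of mildly dissipative billiards. They find the area lying below the attractor from the area that the dissipation pushes across one invariant curve of the conservative map. The small parameter cancels, and nothing has to be known about the chaotic region beyond the curve. We apply this count to an arbitrary invariant set, and we average it over a Cantor family of KAM curves. The average is encoded by a Lipschitz function, which is an \emph{exact} first integral of the non-integrable map. Volume counts are also classical in the integrable theory \cite{Arnold,Nei}, and Sobolev first integrals play a related role for diffusions with a large drift \cite{BHN}.

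\begin{remark}
For a fixed non-integrable map close to $f$, Theorem \ref{thm capture} shows that the upper and lower limits of the probability, as $\e\to0$, are both close to Arnold's value. We do not claim that they are equal. The method is two-dimensional, since it needs KAM curves to separate the phase space.
\end{remark}

\section{Area balance and first integrals}\label{sec prelim}

This section contains the two tools used in all the proofs. Throughout the paper, the constant $C$ may change from line to line.

\subsection{The balance identity}

Let $g=f\circ h$, where $f$ preserves the area and $h=\id+\e Z$ is a diffeomorphism. For a function $\varphi$, we set
\[
L\varphi:=\frac{(\varphi\circ h)\det Dh-\varphi}{\e}\,.
\]
We write $L_n$ for the operator associated with $h_n$.

\begin{lemma}\label{lem balance}
Let $B$ be a Borel set with $g^{-1}(B)=B$. Let $\varphi$ be a bounded Borel function such that $\varphi\circ f=\varphi$ and $B\cap\operatorname{supp}\varphi$ is bounded. Then $\int_BL\varphi\,dm=0$.
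\end{lemma}

\begin{proof}
Changing variables, $\int_B\varphi\,dm=\int_B(\varphi\circ g)\det Dg\,dm$. Moreover $\varphi\circ g=\varphi\circ h$ and $\det Dg=\det Dh$.
\end{proof}

If $\varphi$ is Lipschitz, then for almost every $z$,
\begin{equation}\label{eq L}
L\varphi(z)=\int_0^1\nabla\varphi\big(z+u\e Z(z)\big)\cdot Z(z)\,du+\varphi(h(z))\big(\dv Z(z)+\e\det DZ(z)\big).
\end{equation}
For small $\e$, the maps $\id+u\e Z$ are $C^1$-close to the identity near a given compact set. For functions supported in this set, we deduce that $\|L\varphi\|_{L^1}\le C\|\varphi\|_{W^{1,1}}$. If moreover $\varphi$ is piecewise smooth, with corners along finitely many smooth curves, then $\|L\varphi-\dv(\varphi Z)\|_{L^1}\le C_\varphi\e$. Consequently, for such a $\varphi$, for any Lipschitz first integral $\tilde\varphi$ of $f$ supported in the same compact set, and for any invariant set $B$,
\begin{equation}\label{eq key}
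\Big|\int_B\dv(\varphi Z)\,dm\Big|\le C\|\tilde\varphi-\varphi\|_{W^{1,1}}+C_\varphi\e\,.
\end{equation}
The constants depend on $Z$ only through a local $C^1$ bound, and they depend neither on $f$ nor on $B$. A merely approximate first integral would produce an error proportional to $1/\e$, which is why we need exact ones.

\subsection{Lipschitz first integrals}

Let $\T:=\R/\Z$ and $T_{\beta,t}(x,y):=(x+\beta+ty,y)$. We use the KAM theorem with Lipschitz dependence on the frequency. It is due to Lazutkin and P\"oschel \cite{Laz,Pos}, and P\"oschel's estimates were established for maps by Shang \cite{Shang}.

\begin{theorem}[\cite{Pos,Shang}]\label{thm KAM}
There are $\ell\in\N$ and $\delta_0,C>0$ with the following property. Let $\Delta$ be an interval of length between $1$ and $3$, and let $F\colon\T\times\Delta\to\T\times\R$ be a smooth exact area-preserving embedding with $\|F-T_{0,1}\|_{C^\ell}\le\delta\le\delta_0$. Then there is a compact set $K\subset\Delta$ of irrational numbers, with $|\Delta\setminus K|\le C\delta^{1/3}$, such that for each $\omega\in K$ the map $F$ has an invariant graph $y=\omega+u_\omega(x)$, on which it is conjugate to the rotation by $\omega$. Moreover,
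\[
\|u_\omega\|_{C^1}\le C\delta^{1/3},\qquad\|u_\omega-u_{\omega'}\|_{C^0}\le C\delta^{1/3}|\omega-\omega'|\,.
\]
\end{theorem}

In these references the result is expressed through a Diophantine constant $\gamma\gg\sqrt\delta$. The omitted frequencies have measure $O(\gamma)$, and the curves are parametrized as $\xi\mapsto(\xi+U,\omega+\gamma V)$, where $U$, $V$ and their first derivatives in $\xi$ and $\omega/\gamma$ are $O(\delta/\gamma^2)$. The form above is obtained by eliminating $\xi$ and taking $\gamma=\delta^{1/3}$.

We need the following consequence, which is uniform in the size of the twist. Its proof is given in Appendix \ref{app}.

\begin{lemma}\label{lem J}
There are $\delta_1,C>0$ with the following property. Let $\beta\in\R$, $0<|t|\le1$ and $\delta\le\delta_1$. Let $F$ be a smooth exact area-preserving embedding of $\T\times[-\frac14,\frac54]$ with $\|F-T_{\beta,t}\|_{C^\ell}\le|t|\delta$. Then there is a Lipschitz function $J\colon\T\times\R\to[0,1]$ such that:
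\begin{enumerate}
\item $J$ is an average of indicator functions of the upper sides of $F$-invariant $C^1$ graphs, which lie in $\T\times(0,1)$ and have slope at most $1$;
\item $|\nabla J|\le C$, and $|J-y|\le C\delta^{1/3}$ on $\T\times[0,1]$;
\item $|\nabla J-(0,1)|\le C\delta^{1/3}$ on $\T\times[0,1]$, outside a set of area at most $C\delta^{1/3}$.
\end{enumerate}
\end{lemma}

We will apply the lemma to diffeomorphisms of $M$ read in a chart around an annulus, which we call a \emph{window}. Every simple closed curve separates $M$. Hence, by the first item, $J$ extends by $0$ and $1$ to a first integral defined on the whole of $M$.

\section{Capture near an integrable map}\label{sec capture}

In this section $(g_n)$ is a weak perturbation of an integrable map $f$. On each edge we use area-preserving action-angle coordinates $(x,I)$, so that $f(x,I)=(x+\omega(I),I)$ with $\omega'\neq0$ almost everywhere. We let $\Phi(I)$ be the flux of $Z$ in the direction of increasing $I$.

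Consider a window $\{I_0\le I\le I_0+s\}$, with $I_0$ in a compact set where $\omega'\ne0$, and let $y:=(I-I_0)/s$. In the coordinates $(x,y)$ we have $f=T_{\omega(I_0),s\omega'(I_0)}+O(s^2)$ in the $C^\ell$ norm. Therefore:
\begin{equation}\label{eq windows}
\text{for small $s$ and $n\ge n(s)$, Lemma \ref{lem J} applies to $f_n$ with $\delta=Cs$.}
\end{equation}

\subsection{Limits of invariant sets}

\begin{proposition}\label{prop Kirchhoff}
Let $B_n$ be Borel sets with $g_n^{-1}(B_n)=B_n$, and assume that $\one_{B_n}\to\theta$ in the weak-$*$ topology of $L^\infty(M)$. Up to a null set, the following holds.
\begin{enumerate}
\item The function $\theta$ is constant on each subinterval of an edge where $\Phi$ does not vanish.
\item At each separatrix $\Sigma$ we have $\sum_e\theta_e\Phi_e(\Sigma)=0$. The sum is over the adjacent edges with $\Phi_e(\Sigma)\neq0$, and $\theta_e$ is the value of $\theta$ on $e$ near $\Sigma$.
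\end{enumerate}
\end{proposition}

\begin{proof}
For $\psi$ continuous with compact support, we have $\int_{B_n}\psi=\int_{B_n}(\psi\circ g_n)\det Dg_n$. In the limit, $\theta\circ f=\theta$. Since $\omega(I)$ is irrational for almost every $I$, the function $\theta$ depends only on $I$ on each edge.

\begin{claim}
Let $\varphi$ be Lipschitz, compactly supported, constant on closed orbits and constant near each vertex. Then $\int\theta\dv(\varphi Z)\,dm=0$.
\end{claim}

\begin{proof}[Proof of the claim]
The integral is continuous for the $W^{1,1}$ norm of $\varphi$. On each edge, $d\varphi/dI$ can be approximated in $L^1$ by a step function with the same integral, whose steps are closed dyadic intervals contained in the open set $\{\omega'\neq0\}$. We may thus assume that $d\varphi/dI$ has this form.

Cut these intervals into windows of equal small width $s$. On each window, $\varphi=c+c'sy$, where $c'$ is bounded independently of $s$. By \eqref{eq windows}, for large $n$ we may replace this expression with $c+c'sJ$, which has the same boundary values. We obtain a Lipschitz first integral $\varphi_n$ of $f_n$ with $\|\varphi_n-\varphi\|_{W^{1,1}}\le Cs^{1/3}$. By \eqref{eq key},
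\[
\Big|\int_{B_n}\dv(\varphi Z_n)\,dm\Big|\le Cs^{1/3}+C_\varphi\e_n\,.
\]
We let $n\to\infty$, and then $s\to0$.
\end{proof}

For $\varphi=\chi(I)$ supported in an edge, the claim reads $\int\theta\,(\chi\Phi)'\,dI=0$. Where $\Phi\neq0$, the product $\chi\Phi$ is an arbitrary test function. This proves the first item.

For the second one, let $I$ be the area between $\Sigma$ and the closed orbit, on each adjacent edge. Take $\varphi=1$ on $\Sigma$ and $\varphi=\chi(I)$ on these edges, where $\chi$ is non-increasing, equal to $1$ near $0$, and equal to $0$ for $I\ge s$. Since $\Sigma$ has zero area, the claim gives $\sum_e\int_0^s\theta\,(\chi\Phi)'\,dI=0$. If $\Phi_e(\Sigma)\neq0$, the term of $e$ equals $-\theta_e\Phi_e(\Sigma)$ for small $s$. If $\Phi_e(\Sigma)=0$, this term is $O(s)$, because $\Phi'$ is bounded. We conclude by letting $s\to0$.
\end{proof}

\begin{remark}\label{rem exact}
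The exactness of $f_n$ was only used in the windows. Hence the first item holds without it on edges made of contractible orbits.
\end{remark}

\subsection{One-way curves and proof of Theorem \ref{thm capture}}

The next lemma provides the boundary values for Proposition \ref{prop Kirchhoff}.

\begin{lemma}\label{lem trap}
Let $\Gamma$ be a closed orbit, and assume that the flux of $Z$ through $\Gamma$ is positive towards its side $D$. Let $W$ be a neighborhood of $\Gamma$. For large $n$, there is a domain $D_n$, bounded by a simple closed curve in $W$ and equal to $D$ outside $W$, such that $g_n(\overline{D_n})\subset D_n$.
\end{lemma}

\begin{proof}
After moving $\Gamma$ slightly, we may assume that $\Gamma=\{I=0\}$, that $\omega_0:=\omega(0)$ is irrational, that $\omega'(0)\neq0$, and that $D$ is the side $\{I>0\}$. Applying \eqref{eq windows} with $s=s_n\to0$ slowly, we obtain $f_n$-invariant graphs $I=w_n(x)$ with $\|w_n\|_{C^1}\to0$. Set $\rho_n:=I-w_n(x)$. The function $\rho_n\circ f_n-\rho_n$ vanishes on the graph, and its gradient tends to zero uniformly near $\Gamma$. Hence $\rho_n\circ f_n=(1+o(1))\rho_n$ there.

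Let $v(x)$ be the $I$-component of $Z$ along $\Gamma$; its mean is $\Phi(0)>0$. We approximate $v-\Phi(0)$ by a trigonometric polynomial of zero mean, and solve the cohomological equation for it. This gives a smooth function $u$ such that
\[
u(x)+v(x)-u(x+\omega_0)>\Phi(0)/2,\qquad\forall\,x\in\T\,.
\]
Let $\Gamma_n:=\{\rho_n=\e_nu(x)\}$, and let $D_n$ be its upper side. Uniformly in $z=(x,I)\in\Gamma_n$, the point $g_n(z)$ has angle $x+\omega_0+o(1)$, and
\[
\rho_n(g_n(z))=(1+o(1))\,\rho_n(h_n(z))=\e_n\big(u(x)+v(x)+o(1)\big).
\]
Thus $g_n(\Gamma_n)\subset D_n$ for large $n$. As $g_n$ is a homeomorphism close to $f$ near $\Gamma$, it maps $D_n$ onto the upper side of $g_n(\Gamma_n)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm capture}]
The sets $C_n$ are invariant. It is enough to prove that every weak-$*$ limit point $\theta$ of $(\one_{C_n})$ equals $P_D$ on the set of points which drift into $D$.

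Lemma \ref{lem trap}, applied to closed orbits in $D$ arbitrarily close to $\Gamma$, shows that $\theta=1$ on $D$. By the first item of Proposition \ref{prop Kirchhoff}, $\theta$ is constant along each edge of the path from $z$ to $\Gamma$, and it equals $1$ along the last one.

Let $\Sigma$ be a separatrix of the path, and let $e$ be an adjacent edge which is not on the path. The far side of a closed orbit of $e$ is disjoint from $D$. If this orbit is close to $\Sigma$, the flux is positive towards the far side. Lemma \ref{lem trap} then shows that $\theta_e=0$. The second item of Proposition \ref{prop Kirchhoff} reduces to
\[
\theta_{\rm in}\,|\Phi_{\rm in}(\Sigma)|=\theta_{\rm out}\,\Phi_{\rm out}(\Sigma)\,.
\]
Going backwards along the path, we obtain $\theta=P_D$.
\end{proof}

\section{Sinks born from elliptic points}\label{sec elliptic}

Proposition \ref{prop Kirchhoff} gives no information at scales which shrink with $\e_n$. To reach the sink, we use \eqref{eq key} at every scale and check that the errors are summable.

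\subsection{Proof of Theorem \ref{thm elliptic}}

The sequence $(g_n^q)$ is a weak perturbation of $f^q$ with drift $\sum_{i<q}(f^i)^*Z$, so we may assume that $q=1$. The whole argument takes place in a disc around $p$, where exactness is automatic.

By the Birkhoff normal form theorem, there are area-preserving complex coordinates, converging with $n$ in the $C^\infty$ topology, in which
\begin{equation}\label{eq BNF}
f_n(z)=z\,e^{2\pi i(\alpha_n+\tau_n|z|^2)}+R_n(z),\qquad\tau_n\to\tau\neq0\,.
\end{equation}
The remainders $R_n$ are bounded in $C^\infty$ and have zero $3$-jet at the origin.

By the implicit function theorem, $g_n$ has a fixed point $p_n=O(\e_n)$, which is its only fixed point in a neighborhood of fixed size. Moreover $Dg_n(p_n)=Df_n(0)+O(\e_n)$. The eigenvalues stay away from the real axis. Hence there is an affine map $A_n=\id+O(\e_n)$ such that $A_n^{-1}g_nA_n$ fixes $0$ and has a complex linear derivative there.

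We replace $g_n$ with this conjugate, keep $f_n$, and redefine $h_n:=f_n^{-1}g_n=\id+\e_nZ_n$. The new fields $Z_n$ are still bounded in $C^2$, and they satisfy
\begin{equation}\label{eq Zn}
Z_n(0)=0,\qquad DZ_n(0)z=\zeta_nz,\quad\zeta_n\in\mathbb C\,.
\end{equation}
The Jacobian at the fixed point is unchanged, so $|1+\e_n\zeta_n|^2=1+\e_n(\dv Z(p)+o(1))$. Thus $\operatorname{Re}\zeta_n\le-2c$ for some $c>0$ and all large $n$. By \eqref{eq BNF} and \eqref{eq Zn}, if $r_0$ is small, then
\[
|g_n(z)|\le|z|\,(1-c\e_n+C|z|^3),\qquad|z|\le r_0\,.
\]
So the origin is a sink, and its basin $B_n$ contains the disc of radius $r_n:=c'\e_n^{1/3}$, for some $c'>0$. Let $\theta_n(r)$ be the proportion of the annulus $\{r^2\le|z|^2\le2r^2\}$ occupied by $B_n$.

\begin{claim}
For $r_0$ small, $n$ large and $r_n/2\le r\le r_0$, we have $|\theta_n(r)-\theta_n(\sqrt2r)|\le Cr^{1/3}$.
\end{claim}

\begin{proof}[Proof of the claim]
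We work in the variable $w:=z/r$, and set $x:=\arg(w)/2\pi$ and $I:=|w|^2$. By \eqref{eq BNF},
\[
f_n(x,I)=(x+\alpha_n+\tau_nr^2I,\,I)+O(r^3)
\]
in the $C^\ell$ norm on $\{\frac12\le I\le5\}$. Hence Lemma \ref{lem J} applies on the two windows $\{1\le I\le2\}$ and $\{2\le I\le4\}$, with $|t|$ comparable to $r^2$ and $\delta=Cr$. Let $J_1,J_2$ be the resulting first integrals.

Define $\chi$ by $I\chi(I)=I-1$ on $[1,2]$, by $I\chi(I)=2-I/2$ on $[2,4]$, and by $\chi=0$ elsewhere. Let $\varphi:=\chi(I)$ and $\tilde\varphi:=\chi(1+J_1+2J_2)$. As $\chi$ is smooth on each window, $\|\tilde\varphi-\varphi\|_{W^{1,1}}\le Cr^{1/3}$.

By \eqref{eq Zn}, the drift in the variable $w$ is $\zeta_nw+O(r)$ in the $C^1$ norm. Since $\e_n\le Cr^3$, inequality \eqref{eq key} yields
\[
\Big|\int_{B_n}\dv(\varphi\,\zeta_nw)\,dm(w)\Big|\le Cr^{1/3}.
\]
Now $\dv(\varphi\,\zeta_nw)=2\operatorname{Re}\zeta_n\,(I\chi)'$. The integral therefore equals $2\pi\operatorname{Re}\zeta_n\,\big(\theta_n(r)-\theta_n(\sqrt2r)\big)$, and the claim follows.
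\end{proof}

We have $\theta_n(r)=1$ for $r\le r_n/\sqrt2$. Summing the claim along the radii $2^{-j/2}r$, we get $1-\theta_n(r)\le Cr^{1/3}$ for all $r\le r_0$. A second summation, over the annuli which fill the disc of radius $r$, gives the estimate of the theorem in the present coordinates. Our changes of coordinates are uniformly bi-Lipschitz, so the proof is complete.\qed

\subsection{Consequences and an example}

\begin{proof}[Proof of Corollary \ref{cor basins}]
Let $\theta$ be a weak-$*$ limit point of $(\one_{B_n(p)})$. The flux through the small closed orbits around $p$ is positive inwards, so $\theta$ is constant on a neighborhood of $\overline D$. By Theorem \ref{thm elliptic} with $r\to0$, this constant is $1$. The trapping domains used on the edges off the path stay away from $p_n$, so they do not meet $B_n(p)$. The proof of Theorem \ref{thm capture} now applies without change.

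In the second case, the flux through every closed orbit is positive inwards. A separatrix has one outer edge, and all the other adjacent edges are inner ones. Hence $z$ drifts towards every center surrounded by its orbit. At each separatrix the ratios $\Phi_{\rm out}/|\Phi_{\rm in}|$ add up to $1$, and every maximal inward path ends at a center. The limit densities of the disjoint sets $B_n(p)$ therefore add up to $1$ almost everywhere.
\end{proof}

As an example, consider the forced pendulum with friction and torque,
\begin{equation}\label{eq pend}
\ddot x+\sin x=\mu\,\partial_xU(x,t)-\e(\dot x-\nu),
\end{equation}
where $U$ is smooth on $\R/2\pi\Z\times\T$. The separatrix $\dot x=\pm2\cos(x/2)$ bounds an eye of area $16$. The flux entering the eye is $8-2\pi\nu$ from above and $8+2\pi\nu$ from below. If $\nu<-4/\pi$, an orbit coming from above thus converges to the central sink with limit probability $2/(1+\pi|\nu|/4)$, as $(\mu,\e)\to(0,0^+)$ in any manner.

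For $|\nu|<4/\pi$, we can identify the limit of the Birkhoff attractor $\Lambda_{\mu,\e}$ of the time-one map. Recall that this is the smallest invariant continuum which separates the cylinder into two components \cite{LC,BFL}. Limits of Birkhoff attractors for vanishing dissipation were considered in \cite{AHV}.

\begin{corollary}
Let $|\nu|<4/\pi$. As $(\mu,\e)\to(0,0^+)$, the set $\Lambda_{\mu,\e}$ converges to the closed eye in the Hausdorff distance. The region below $\Lambda_{\mu,\e}$ has limit density $\frac12+\frac{\pi\nu}8$ throughout the eye.
\end{corollary}

\begin{proof}
By Lemma \ref{lem trap}, every neighborhood of the closed eye eventually contains an essential trapping annulus, and so it contains $\Lambda_{\mu,\e}$. The region below $\Lambda_{\mu,\e}$ is invariant, and any limit $\theta$ of its indicator function is $1$ below the eye and $0$ above it. By Proposition \ref{prop Kirchhoff}, $16\theta=8+2\pi\nu$ in the eye. As $0<\theta<1$, every disc in the eye eventually meets both this region and its complement. It then meets $\Lambda_{\mu,\e}$.
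\end{proof}

\section{The spin-orbit problem}\label{sec spin}

This section contains the proof of Theorem \ref{thm spin}. We first find the area of the basin in the resonant zone. We then carry this information to the strip $\{a<\dot x<b\}$ by means of one first integral, with errors small compared with $\sqrt\mu$.

We replace $x$ with $x-kt$, shift it by $\pi$ if $c_k<0$, and rescale $\mu$. In this way we may assume that $k=0$, $c_0=1$, $\nu<0$ and $0<a<b<1$. We fix sequences $\mu=\mu_n\to0$ and $\eta=\eta_n=o(\mu_n)$, and set $y:=\dot x$ and $W(x,t):=\sum_jc_j\sin(x-jt)$. Let $G_n$ be the time-$2\pi$ map of \eqref{eq spin}, and let $F_n$ be the same map for $\eta=0$.

\subsection{The resonant zone}

\begin{proposition}\label{prop inner}
For large $n$, the map $G_n$ has a sink corresponding to the resonance. Its basin $B_n$ does not meet $\{y\le-3\sqrt\mu\}$, and for each fixed $R\ge3$,
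\[
m\big(B_n\cap\{y\le R\sqrt\mu\}\big)=(16+o(1))\sqrt\mu\,.
\]
\end{proposition}

\begin{proof}
In the variables $Y:=y/\sqrt\mu$ and $s:=\sqrt\mu\,t$, the equation becomes
\[
x'=Y,\qquad Y'=-W(x,s/\sqrt\mu)-\sigma_1-\sigma_2Y,\qquad\text{where }\sigma_1:=\frac{\eta|\nu|}{\mu},\quad\sigma_2:=\frac\eta{\sqrt\mu}\,.
\]
Note that $\sigma_1\to0$ and $\sigma_2/\sigma_1\to0$. Choose integers $q_n$ with $2\pi q_n\sqrt\mu\to1$. Let $\Psi_n^{\sigma_1,\sigma_2}$ be the flow map of this system after $q_n$ periods, with $\sigma_1,\sigma_2$ regarded as free parameters.

The periodic substitution $Y\mapsto Y+\sqrt\mu\int_0^t(W(x,u)-\sin x)\,du$ is the identity at $t=0$. It replaces $W$ with $\sin x$, up to terms which are $O(\sqrt\mu)$ together with all their derivatives in $(x,Y,\sigma_1,\sigma_2)$. Hence $\Psi_n$ converges in $C^\infty_{\rm loc}$, jointly in these four variables, to the time-one map of the averaged system. Let $f$ be the time-one map of the pendulum $Y^2/2-\cos x$. It is integrable, and its center is generic, with multipliers $e^{\pm i}$. We regard $g_n:=G_n^{q_n}=\Psi_n^{\sigma_1,\sigma_2}$ as a perturbation of $f$ in two ways.

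First, take $f_n=\Psi_n^{\sigma_1,0}$ and $\e_n=\sigma_2$, so that $\dv Z=-1$. These maps $f_n$ preserve the area but are not exact, which matters neither for Theorem \ref{thm elliptic} nor inside the eye (Remark \ref{rem exact}). We obtain a sink $p_n$ of $g_n$. The map $G_n$ commutes with $g_n$ and tends to the identity in the variables $(x,Y)$. Since $p_n$ is the only fixed point of $g_n$ near the center, it is a sink of $G_n$, with the same basin $B_n$. As in the proof of Corollary \ref{cor basins}, any limit point $\theta$ of $(\one_{B_n})$ equals $1$ on the whole eye.

Second, take $f_n=\Psi_n^{0,0}$, which is exact, and $\e_n=\sigma_1$. The flux is now $2\pi$ downwards through every rotating orbit, and it is zero through every orbit of the eye. By Lemma \ref{lem trap}, the set $B_n$ eventually avoids $\{Y\le-3\}$, and $\theta=0$ below the eye. By Proposition \ref{prop Kirchhoff}, $\theta=0$ above the eye as well. Thus $\theta$ is the indicator function of the eye, whose area is $16$.
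\end{proof}

\subsection{A first integral between two resonances}

Fix $\sigma\in(0,1)$ with $(1+\sigma)b<1$. Given a large $R$, consider the numbers $d=b(1+\sigma)^{-i}$, $i\ge1$, which are at least $R\sqrt\mu$. Let $d_*\in[R\sqrt\mu,2R\sqrt\mu]$ be the smallest of them. We set
\[
\kappa:=R^{-1/3},\qquad\bar y:=\min(\max(y,d_*),b)\,.
\]
From now on, constants are independent of $R$ and $n$, and $n$ is large in terms of $R$.

\begin{lemma}\label{lem outer}
The map $F_n$ has a Lipschitz first integral $\tilde y$ with values in $[d_*,b]$ such that:
\begin{enumerate}
\item $|\nabla\tilde y|\le C$, $|\tilde y-\bar y|\le C\kappa\sqrt\mu$, and $\tilde y=b$ for $y\ge b+C\kappa\sqrt\mu$;
\item $|\nabla\tilde y-\nabla\bar y|\le C\kappa$ outside a set of area at most $C\kappa\sqrt\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Hamiltonian of $F_n$ is $y^2/2-\mu\sum_jc_j\cos(x-jt)$. On $\{d_*/2\le\hat y\le(1+\sigma)b\}$, we make the periodic canonical change of variables
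\[
y=\hat y+\mu\,\partial_xS,\qquad\hat x=x+\mu\,\partial_{\hat y}S,\qquad S(x,\hat y,t):=\sum_jc_j\frac{\sin(x-jt)}{\hat y-j}\,.
\]
The new Hamiltonian is $\hat y^2/2+\mu^2(\partial_xS)^2/2$.

Where $\hat y$ is comparable to $d$, the function $S$ and its derivatives in $(x,\hat y/d)$ are $O(1/d)$. In the scaled variables $(x,y/d)$, the change is therefore $O(\mu/d^2)$-close to the identity, and the remainder generates a vector field of size $O(\mu^2/d^3)$. Both estimates hold in the $C^\ell$ norm. Hence Lemma \ref{lem J} applies to $F_n$ on the window $\{d\le\hat y\le(1+\sigma)d\}$, with twist parameter $\sigma d$ and with $\delta=C\mu^2/d^4\le CR^{-4}$. Let $J_d$ be the resulting first integral, and set
\[
\tilde y:=d_*+\sum_d\sigma d\,J_d\,.
\]

On the window of index $d$, we return to the variables $(x,y/d)$ and then to $(x,y)$. We find that $|\nabla\tilde y|\le C$, that $|\tilde y-y|\le Cd\delta^{1/3}$, and that $|\nabla\tilde y-(0,1)|\le C\delta^{1/3}\le C\kappa$ outside a set of area $Cd\delta^{1/3}$. Moreover,
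\[
\sum_dd\,\delta^{1/3}\le C\mu^{2/3}\sum_dd^{-1/3}\le C\mu^{2/3}(R\sqrt\mu)^{-1/3}=C\kappa\sqrt\mu\,.
\]
Below and above the windows, $\tilde y$ equals $d_*$ and $b$ respectively. Finally, $|y-\hat y|\le C\mu/d_*\le C\kappa\sqrt\mu$ on the boundary of their union. Both items follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm spin}}

By smooth dependence on the parameters, $G_n=F_n\circ(\id+\eta Z_n)$ with $Z_n\to Z$ in $C^1_{\rm loc}$. The field $Z$ is computed at $\mu=0$: its $y$-component is $-2\pi(y-\nu)$, and $\dv Z=-2\pi$. For the moment we also allow $a=0$. We define $\chi$ on $[0,b]$ by
\[
(y-\nu)\chi(y)=|\nu|\min\Big(1,\frac{b-y}{b-a}\Big),
\]
so that $\chi(0)=1$ and $\chi(b)=0$. The function $\varphi_n:=\chi(\tilde y)$ is a first integral of $F_n$. By Proposition \ref{prop inner}, its support meets $B_n$ in a bounded set. Lemma \ref{lem balance} gives $\int_{B_n}L_n\varphi_n\,dm=0$.

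We evaluate $L_n\varphi_n$ with \eqref{eq L}, where all terms are bounded. Let $E$ be the union of the exceptional set of Lemma \ref{lem outer} and of the $C\kappa\sqrt\mu$-neighborhoods of the circles $y=d_*$, $y=a$ and $y=b$. Since $\eta=o(\sqrt\mu)$, the pairs $(z,u)$ with $z+u\eta Z_n(z)\in E$ contribute $O(\kappa\sqrt\mu)$ to the integral. For the other pairs, the integrand is as follows:
\begin{itemize}
\item[--] for $y<d_*$, it equals $-2\pi\chi(d_*)+O(\kappa)=-2\pi+O(\kappa)$;
\item[--] for $d_*<y<b$, it equals $-2\pi\big((y-\nu)\chi\big)'+O(\kappa)=\frac{2\pi|\nu|}{b-a}\one_{\{y>a\}}+O(\kappa)$;
\item[--] for $y>b$, it vanishes.
\end{itemize}
Let $N_n(a):=\mu^{-1/2}\,m\big(B_n\cap\{\max(a,d_*)<y<b\}\big)$. Proposition \ref{prop inner}, applied with $R$ and $2R$, gives $m(B_n\cap\{y<d_*\})=(16+o(1))\sqrt\mu$. Thus, for large $n$,
\begin{equation}\label{eq final}
\Big|\frac{|\nu|}{b-a}N_n(a)-16\Big|\le C\kappa\,\big(1+N_n(0)\big).
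\end{equation}
For $a=0$ and $R$ large, this shows that $N_n(0)$ is bounded, independently of $R$. For $a>0$ and $n$ large, $N_n(a)$ does not depend on $R$. Letting $n\to\infty$ and then $R\to\infty$ in \eqref{eq final}, we obtain $N_n(a)\to16(b-a)/|\nu|$. The strip has area $2\pi(b-a)$, so the proportion occupied by $B_n$ is $(1+o(1))\,8\sqrt\mu/(\pi|\nu|)$. Undoing the normalizations gives the theorem.\qed

\appendix
\section{Proof of Lemma \ref{lem J}: first integrals for a small twist}\label{app}

We first reduce to a twist of order one. Let $T:=T_{\beta,t}$ and $q:=\lceil1/|t|\rceil$, so that $1\le q|t|\le2$. We write
\[
F^q=T^q\circ E_{q-1}\circ\dots\circ E_0,\qquad E_j:=T^{-j-1}\circ F\circ T^j\,.
\]
The maps $T^j$, $|j|\le q$, are affine, preserve $y$, and have bounded linear parts. Hence $\|E_j-\id\|_{C^\ell}\le C|t|\delta$. By the chain rule,
\[
\|E\circ G-\id\|_{C^\ell}\le\|G-\id\|_{C^\ell}+C\|E-\id\|_{C^\ell}\qquad\text{whenever }\|G-\id\|_{C^\ell}\le1\,.
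\]
By induction, for small $\delta$ the map $F^q$ is defined on $\T\times[-\frac18,\frac98]$, and $\|F^q-T^q\|_{C^\ell}\le C\delta$ there.

In the variable $q\beta+qty$, the map $T^q$ becomes $T_{0,1}$, so Theorem \ref{thm KAM} applies to $F^q$. We return to the variable $y$, relabel the curves accordingly, and discard those which are not well inside $\T\times(0,1)$. We are left with a compact set $K\subset[0,1]$ with $|K|\ge1-C\delta^{1/3}$, and with $F^q$-invariant graphs
\[
\Gamma_\omega=\{y=\omega+u_\omega(x)\}\subset\T\times(0,1),\qquad\omega\in K.
\]
They satisfy the estimates of Theorem \ref{thm KAM}, and $F^q$ is minimal on each of them.

These graphs are invariant under $F$. Indeed, $F(\Gamma_\omega)$ meets $\Gamma_\omega$, because $F$ is exact. The intersection is closed and forward invariant under $F^q$, so it is the whole of $\Gamma_\omega$. Both sets are simple closed curves, hence $F(\Gamma_\omega)=\Gamma_\omega$.

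We now extend $\omega\mapsto u_\omega$ to $\R$, affinely on the bounded gaps of $K$ and by constants on the unbounded ones. The function $(x,\omega)\mapsto u_\omega(x)$ is bounded by $C\delta^{1/3}$ and is $C\delta^{1/3}$-Lipschitz. Therefore $(x,\omega)\mapsto(x,\omega+u_\omega(x))$ is a bi-Lipschitz homeomorphism. The second component $\Omega$ of its inverse satisfies
\[
|\Omega-y|\le C\delta^{1/3},\qquad|\nabla\Omega-(0,1)|\le C\delta^{1/3}\quad\text{almost everywhere}.
\]
We set
\[
J:=\frac1{|K|}\int_K\one_{\{\Omega>\omega\}}\,d\omega\,.
\]
The first item holds by construction. Moreover, $\nabla J=|K|^{-1}\one_K(\Omega)\nabla\Omega$ almost everywhere, and the set $\{\Omega\notin K\}$ has area at most $C\delta^{1/3}$ in $\T\times[0,1]$. The other two items follow.\qed

\begin{thebibliography}{FGHY96}

\bibitem[AHV26]{AHV} M.-C. Arnaud, V. Humili\`ere and C. Viterbo. Higher dimensional Birkhoff attractors. \emph{J. \'Ec. polytech. Math.} 13 (2026), 759--808.

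\bibitem[Arn63]{Arnold} V. I. Arnold. Small denominators and problems of stability of motion in classical and celestial mechanics. \emph{Russian Math. Surveys} 18:6 (1963), 85--191.

\bibitem[BC09]{BC} L. Biasco and L. Chierchia. Low-order resonances in weakly dissipative spin-orbit models. \emph{J. Differential Equations} 246 (2009).

\bibitem[BF00]{BF} M. Brin and M. Freidlin. On stochastic behavior of perturbed Hamiltonian systems. \emph{Ergodic Theory Dynam. Systems} 20 (2000).

\bibitem[BFL23]{BFL} O. Bernardi, A. Florio and M. Leguil. Birkhoff attractors of dissipative billiards. arXiv:2311.07342.

\bibitem[BHN05]{BHN} H. Berestycki, F. Hamel and N. Nadirashvili. Elliptic eigenvalue problems with large drift and applications to nonlinear propagation phenomena. \emph{Comm. Math. Phys.} 253 (2005).

\bibitem[CC08]{CC} A. Celletti and L. Chierchia. Measures of basins of attraction in spin-orbit dynamics. \emph{Celestial Mech. Dynam. Astronom.} 101 (2008).

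\bibitem[CI81]{CI} B. V. Chirikov and F. M. Izraelev. Degeneration of turbulence in simple systems. \emph{Physica D} 2 (1981).

\bibitem[FGHY96]{FGHY} U. Feudel, C. Grebogi, B. R. Hunt and J. A. Yorke. Map with more than 100 coexisting low-period periodic attractors. \emph{Phys. Rev. E} 54 (1996).

\bibitem[GP66]{GP} P. Goldreich and S. Peale. Spin-orbit coupling in the solar system. \emph{Astron. J.} 71 (1966), 425--438.

\bibitem[Iti26]{Itin} A. Itin. Physics-inspired optimizers beyond the edge of stability: period-two orbits and delayed instability. arXiv:2610.27321.

\bibitem[Laz93]{Laz} V. F. Lazutkin. \emph{KAM Theory and Semiclassical Approximations to Eigenfunctions}. Springer, 1993.

\bibitem[LC88]{LC} P. Le Calvez. Propri\'et\'es des attracteurs de Birkhoff. \emph{Ergodic Theory Dynam. Systems} 8 (1988), 241--310.

\bibitem[LSN62]{LSN} I. M. Lifshitz, A. A. Slutskin and V. M. Nabutovskii. Motion of charged quasiparticles in a varying inhomogeneous electromagnetic field. \emph{Soviet Phys. JETP} 14 (1962).

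\bibitem[LT85]{LT} M. A. Lieberman and K. Y. Tsang. Transient chaos in dissipatively perturbed, near-integrable Hamiltonian systems. \emph{Phys. Rev. Lett.} 55 (1985).

\bibitem[Nei17]{Nei} A. Neishtadt. Averaging method for systems with separatrix crossing. \emph{Nonlinearity} 30 (2017).

\bibitem[NO21]{NO} A. Neishtadt and A. Okunev. Averaging and passage through resonances in two-frequency systems near separatrices. Preprint, 2021.

\bibitem[P\"os82]{Pos} J. P\"oschel. Integrability of Hamiltonian systems on Cantor sets. \emph{Comm. Pure Appl. Math.} 35 (1982), 653--696.

\bibitem[Sha00]{Shang} Z. Shang. A note on the KAM theorem for symplectic mappings. \emph{J. Dynam. Differential Equations} 12 (2000), 357--383.

\bibitem[SV10]{SV} C. Sim\'o and A. Vieiro. Planar radial weakly dissipative diffeomorphisms. \emph{Chaos} 20 (2010).

\end{thebibliography}
\end{document}
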